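# On the exact number of types in sparse and dense graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pilipczuk, Siebertz and Toruńczyk showed that a first order formula $\varphi(\bar x,\bar y)$ has $O(|A|^{|\bar x|+\varepsilon})$ types over a vertex set $A$ in a nowhere dense class, and $O(|A|^{|\bar x|})$ types in a class of bounded expansion. We replace both bounds by one with the exact exponent and an optimal error term, valid in every monadically dependent class of relational structures. The error term is the edge density of a definable graph on at most $|A|$ vertices. In nowhere dense classes it is the density of a shallow minor.

We deduce that a graph class satisfies the bound $O(|A|^{|\bar x|})$ for all formulas if and only if all its weakly sparse transductions have bounded expansion. In such a class, for instance one of bounded merge-width or flip-width, the maximum number of types of each formula over $n$ vertices is $\Theta(n^k)$ for an integer $k$. On graphs, the results extend to order-invariant formulas.

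## 1 Introduction

Bounded expansion and nowhere denseness [27] measure sparsity through the density of shallow minors. Their counterparts for dense graphs are defined through logic. A *transduction* colors the vertices arbitrarily, defines a new edge relation by a fixed first order formula, and passes to an induced subgraph. A class is *monadically dependent* if no transduction produces all graphs from it [4]. Nowhere dense classes are monadically dependent [1], and so are classes of bounded twin-width, merge-width [17] or flip-width [30]. Bounds on the number of types are a basic tool for these classes, for example in model checking [13, 16].

**Summary of contribution.** We sharpen the bounds of [28] on the number of types in three ways. We find the exponent of each formula, we identify the factor hidden in $|A|^\varepsilon$, and we characterize the graph classes in which this factor is a constant.

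**Counting types.** For a formula $\varphi(\bar x,\bar y)$, a structure $G$ and $A\subseteq V(G)$, the set of *$\varphi$-types over $A$* is
$$S^\varphi(G/A)=\big\{\{\bar v\in A^{|\bar y|}: G\models\varphi(\bar u,\bar v)\}\ :\ \bar u\in V(G)^{|\bar x|}\big\}.$$
We call $\bar x$ the object variables and $\bar y$ the parameter variables. Given a class $\mathcal C$, let $\pi_\varphi(n)$ be the maximum of $|S^\varphi(G/A)|$ over $G\in\mathcal C$ and $|A|\le n$.

**Theorem 1** ([28]). *If $\mathcal C$ is nowhere dense, then $\pi_\varphi(n)=O(n^{|\bar x|+\varepsilon})$ for every $\varepsilon>0$. If $\mathcal C$ has bounded expansion, then $\pi_\varphi(n)=O(n^{|\bar x|})$.*

The second bound was extended to classes of bounded twin-width by Gajarský et al. [22]. For more general classes, the results we know concern the case $|\bar x|=|\bar y|=1$, called *neighborhood complexity*. Bonamy and Geniet [7] proved that it is linear for bounded merge-width and flip-width. It is $n^{1+o(1)}$ in monadically stable classes [13] and, by a recent theorem of Dreier, Mählmann, McCarty, Pilipczuk and Toruńczyk [14], in all monadically dependent graph classes. A second proof appears in [18]. In another direction, the first bound has been extended to counting logics on nowhere dense classes; see [5].

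**Definable densities.** A *coloring* of $G$ is an expansion by unary predicates, and a *colored formula* may use such predicates. Let $\eta(x,y)$ be a colored formula. A graph $H$ with $V(H)\subseteq V(G)$ is an *$\eta$-graph of $G$* if, in some coloring of $G$, every edge $uv$ of $H$ has a *witness* $w\in V(G)$ with
$$\{a\in V(H):\eta(w,a)\}=\{u,v\}.$$
The *density* of $H$ is $|E(H)|/|V(H)|$. Let $\nabla_\eta(G,n)$ be the maximum of $1$ and the densities of the $\eta$-graphs of $G$ with at most $n$ vertices. In a monadically dependent class, $\nabla_\eta(G,n)\le n^{o(1)}$ (Corollary 5).

**The main result.** A formula is *order-invariant* on $\mathcal C$ if it may use a linear order on the vertices, but on members of $\mathcal C$ its truth does not depend on the order chosen. First order formulas are a special case.

**Theorem 2.** *Let $\mathcal C$ be a monadically dependent class of finite relational structures, and let $\varphi(\bar x,\bar y)$ be a first order formula. There are an integer $0\le k\le|\bar x|$, a colored first order formula $\eta(x,y)$ and a constant $c$ such that:*

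1. *$|S^\varphi(G/A)|\le c\cdot\nabla_\eta(G,|A|)\cdot|A|^k$ for all $G\in\mathcal C$ and nonempty $A\subseteq V(G)$;*
2. *$\pi_\varphi(n)\ge n^k/c$ for all $n\ge1$.*

*If $\mathcal C$ is a class of graphs, the same holds for every order-invariant formula $\varphi$.*

Colored formulas $\varphi$ are covered by applying the theorem to the class of colorings of members of $\mathcal C$. The factor $\nabla_\eta$ cannot be replaced by a smaller one that works for all such formulas. Indeed, if $H$ is an $\eta$-graph, then $\eta(x_1,y_1)\wedge\bigwedge_{i=2}^{\ell}x_i=y_i$ has at least $|E(H)|\cdot|V(H)|^{\ell-1}$ types over $V(H)$. For an individual formula, when $\nabla_\eta$ is unbounded, we do not locate $\pi_\varphi$ more precisely than between the two bounds.

**Classes without an error term.** A graph class is *weakly sparse* if it excludes some $K_{t,t}$ as a subgraph. The next theorem describes the exact range of the second bound of Theorem 1. It assumes no closure property of the class.

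**Theorem 3.** *The following are equivalent for a class $\mathcal C$ of graphs.*

1. *$\pi_\varphi(n)=O(n^{|\bar x|})$ for every first order formula $\varphi(\bar x,\bar y)$.*
2. *For every order-invariant formula $\varphi(\bar x,\bar y)$ there is an integer $k\le|\bar x|$ with $\pi_\varphi(n)=\Theta(n^k)$.*
3. *For every colored formula $\eta(x,y)$, the densities of $\eta$-graphs of members of $\mathcal C$ are bounded.*
4. *Every weakly sparse class transduced from $\mathcal C$ has bounded expansion.*

Condition 4 is the *dense analogue of bounded expansion* of [23]. It holds for classes of bounded flip-width [30], which include those of bounded merge-width [17], bounded twin-width and bounded expansion. To our knowledge, condition 2 is new even for first order formulas on classes of bounded expansion. We do not address the conjectures of [7, 30] that would identify these classes with those of bounded merge-width or flip-width.

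**Sparse graphs.** Let $\nabla_r(G,n)$ be the maximum of $1$ and the densities of the depth-$r$ minors of $G$ with at most $n$ vertices. This is $n^{o(1)}$ in nowhere dense classes and $O(1)$ in classes of bounded expansion. Hence the following statement contains both parts of Theorem 1.

**Theorem 4.** *If $\mathcal C$ is a nowhere dense class of graphs, then the upper bound of Theorem 2 holds with $\nabla_r$ in place of $\nabla_\eta$, for some $r$ depending on $\mathcal C$ and $\varphi$. If $\mathcal C$ is also closed under subgraphs, then for every $r$ there is $\eta$ with $\max_{G\in\mathcal C}\nabla_r(G,n)=O(\max_{G\in\mathcal C}\nabla_\eta(G,n))$.*

**Techniques.** For one object variable we build on the induction on VC-dimension from [14], which loses a power of $\log|A|$. We stop that argument early, so that it loses only a power of $\log K$, where $K$ is the ratio of the number of types to $|A|$. The resulting inequality can be solved for $K$. We also adapt the induction to tuples of parameters.

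The exponent comes from a Zarankiewicz-type bound for definable equivalence relations. It is related in spirit to the integer exponents of subgraph counts in [26]. We pass from vertices to tuples using uniform definability of types, which was applied to neighborhood complexity in [18].

**Organization.** Section 2 collects known facts, and Section 3 studies definable densities. Sections 4 and 5 contain the two main tools, from which Section 6 derives Theorem 2 for first order formulas. Section 7 treats order-invariant formulas. Sections 8 and 9 prove Theorems 3 and 4.

## 2 Preliminaries

Classes are nonempty and consist of nonempty finite structures over a fixed finite relational signature. Formulas are first order unless stated otherwise. A *depth-$r$ minor* is a minor whose branch sets have radius at most $r$. A graph class is *nowhere dense* if for each $r$ its depth-$r$ minors omit some clique. It has *bounded expansion* if for each $r$ they have bounded density. Two vertex sets are *$r$-separated* by $S$ if every path of length at most $r$ between them meets $S$.

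A class is monadically dependent if and only if every colored formula $\varphi(\bar x,\bar y)$ has bounded VC-dimension on the colorings of its members [4, 10]. Equivalently, for every $\eta$, some clique does not occur as an $\eta$-graph. Indeed, from a clique that is an $\eta$-graph we transduce any of its subgraphs by marking witnesses. Conversely, a class that transduces all graphs transduces the $1$-subdivisions of cliques.

We use two facts about bounded VC-dimension.

**Lemma 1** (Eshel and Kaplan [20, Theorem 14]). *If $\varphi(\bar x,\bar y)$ has bounded VC-dimension on $\mathcal C$, then there is a formula $\chi(\bar y,\bar z)$ with the following property. For $G\in\mathcal C$ and $|A|\ge2$, each member of $S^\varphi(G/A)$ equals $\{\bar v\in A^{|\bar y|}:\chi(\bar v,\bar a)\}$ for some $\bar a\in A^{|\bar z|}$.*

**Lemma 2** (Chen, Cheng and Tang [12]). *For every $d$ there is $C\ge1$ such that every nonempty finite set system of VC-dimension at most $d$ has a member that is distinguished from all other members by its trace on some set of at most $C$ points.*

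## 3 Bounds for definable densities

We show that polynomial losses in $\nabla_\eta$ can be absorbed by changing $\eta$.

**Lemma 3.** *For $\mu\ge1$ we have $\nabla_\eta(G,\mu n)\le2\mu\,\nabla_\eta(G,n)$, and likewise for $\nabla_r$.*

*Proof.* Both families of graphs are closed under subgraphs. The case $n=1$ is trivial. If $H$ has $N$ vertices with $2\le n<N\le\mu n$, then a random $n$-vertex induced subgraph has expected density $\frac{n-1}{N-1}\ge\frac1{2\mu}$ times that of $H$. ∎

The next lemma is a bounded-depth density increment, of the kind known for ordinary minors [25].

**Lemma 4.** *Let $H$ exclude $K_t$ as a depth-$2$ minor, and let its density $\delta$ be sufficiently large in terms of $t$. Then $H$ has a depth-$2$ minor $H'$ of density $\Omega_t(\delta^{5/4})$. Moreover, the $1$-subdivision of $H'$ is a depth-$1$ minor of $H$.*

*Proof.* Pass to a subgraph of minimum degree at least $d=\lceil\delta\rceil$. For each vertex $u$, fix a set $N^+(u)$ of $d$ neighbors. Put $j=\lceil d^{1/4}\rceil$.

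For every $v$ there are distinct $u_1,\dots,u_j\in N^+(v)$ and disjoint sets $W_i\subseteq N^+(u_i)$ of size at least $d/2$. To see this, choose them greedily. If the process gets stuck, then at least $d-j$ vertices of $N^+(v)$ each have more than $d/2$ neighbors in a fixed set of size at most $jd$. This gives $\Omega(d^2)$ edges on $O(d^{5/4})$ vertices. However, an $N$-vertex graph without the $1$-subdivision of $K_t$ has $O_t(N^{3/2})$ edges [2], a contradiction.

Declare each vertex a *center* independently with probability $p=\mu/(dj)$, where $\mu=4t\ln(4t)$. The *star* of a center $z$ consists of $z$ and the non-centers $u$ for which $z$ is the only center in $N^+(u)$. Stars are disjoint. Call $v$ *useful* if it lies in no star and is adjacent to at least $t$ stars.

Split $W_1,\dots,W_j$ into $t$ groups of at least $\lfloor j/t\rfloor$ sets each. Then $v$ is useful unless one of the following happens.

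- The vertex $v$ lies in a star. This has probability at most $(d+1)p=o(1)$.
- Some $u_i$ is a center or has two centers in $N^+(u_i)$. This has probability at most $j(p+d^2p^2)=o(1)$.
- Some group contains no center. This has probability at most $te^{-\mu/(4t)}=1/4$.

So $v$ is useful with probability at least $1/2$. Hence in some outcome the number of useful vertices exceeds $1/(4p)$ times the number of centers.

Assign to each useful vertex in turn a previously unused pair of stars adjacent to it. This is always possible. Otherwise all pairs among some $t$ stars are used, and adding each assigned vertex to one of its two stars gives a depth-$2$ model of $K_t$. The assigned pairs are the edges of the required graph $H'$ on the set of stars. ∎

**Corollary 5.** *Let $\mathcal C$ be monadically dependent. For all $\eta$ and $j$ there are $\eta'$ and $c$ with $\nabla_\eta(G,n)^j\le c\,\nabla_{\eta'}(G,n)$ for all $G\in\mathcal C$ and all $n$. In particular, $\nabla_\eta(G,n)=O(n^{1/j})$. If $\mathcal C$ is nowhere dense, the same holds with $\nabla_r,\nabla_{r'}$ in place of $\nabla_\eta,\nabla_{\eta'}$.*

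*Proof.* Consider a depth-$2$ minor of an $\eta$-graph $H$. Mark $V(H)$, a center in each branch set, and the witnesses of the edges of a breadth-first search tree in each branch set. Let $\eta'(x,y)$ say that $y$ is a center joined, by at most two tree edges, to some $u\in V(H)$ with $\eta(x,u)$. The minor is then an $\eta'$-graph on the centers.

Hence these minors omit some clique, and Lemma 4 gives $\nabla_\eta(G,n)^{5/4}=O(\nabla_{\eta'}(G,n))$. Now iterate. For $\nabla_r$, use that a depth-$b$ minor of a depth-$a$ minor is a depth-$(2ab+a+b)$ minor [27]. ∎

**Conventions.** Until the end of Section 6, $\mathcal C$ is monadically dependent and $G$ is a member of $\mathcal C$, possibly colored. *Definable* means defined in a suitable coloring of $G$ by a formula that depends only on the class, the formulas and the integer constants of the statement being proved. Finitely many alternative formulas can be merged into one, using colors as flags.

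We write $X\lesssim_n Y$ if $X\le c\,\nabla_\eta(G,n)^c\,Y$, for some $c$ and $\eta$ depending only on the same data. By Lemma 3, if $m\lesssim_n n$ and $X\lesssim_m Y$, then $X\lesssim_n Y$.

**Lemma 6.** *If two definable equivalence relations on $X\subseteq V(G)$ have at most $m$ classes each, then their intersection has at most $5m\,\nabla_\eta(G,2m)$ classes, for a suitable $\eta$.*

*Proof.* Mark a set of representatives for each relation, and let $\eta(x,y)$ say that $y$ is one of the two representatives of $x$. Classes of the intersection correspond to the ordered pairs of representatives that occur. At most $m$ pairs have equal entries. The others yield an $\eta$-graph on at most $2m$ vertices, with each edge arising at most twice. ∎

## 4 Types of single vertices

**Proposition 7.** *For every colored formula $\varphi(x,\bar y)$ with one object variable and every nonempty $A$, we have $|S^\varphi(G/A)|\lesssim_{|A|}|A|$.*

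*Proof.* We use induction on $s=|\bar y|$. For $s=0$ there are at most two types, so let $s\ge1$.

Let $K\ge1$ be the maximum of $|S^\varphi(G/A')|/|A'|$ over nonempty $A'\subseteq A$. Replace $A$ by a subset attaining this maximum, and put $n=|A|$. It suffices to prove $K\lesssim_n1$.

Put $\lambda=1+\ln K$, and write $X\lessapprox Y$ for $X\le c\,(\lambda\nabla_\eta(G,n))^c\,Y$. By Lemmas 3 and 6, the intersection of two definable equivalence relations with $\lessapprox n$ classes has $\lessapprox n$ classes. Call $U\subseteq A$ *small* if $|U|\le n/K$. We prove the following for $j=0,\dots,s$.

> $(*_j)$ For all small $U_{j+1},\dots,U_s$, the $\varphi$-types have $\lessapprox n$ different traces on $A^j\times U_{j+1}\times\dots\times U_s$.

Statement $(*_0)$ holds with the bound $sn$, by the choice of $K$. Statement $(*_s)$ says that $K\le c(\lambda\nabla_\eta(G,n))^c$. Since $\lambda^c=O(\sqrt K)$, this gives $K\lesssim_n1$.

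Assume $(*_{j-1})$ and fix small sets $U_{j+1},\dots,U_s$. For $a\in A$ and $v\in V(G)$, put
$$Y_a=A^{j-1}\times\{a\}\times U_{j+1}\times\dots\times U_s,\qquad h_v(a)=\{\bar b\in Y_a:\varphi(v,\bar b)\}.$$
We must show that there are $\lessapprox n$ functions $h_v$. The relation $h_v(a)=h_{v'}(a)$ is definable, and we have two bounds.

**(A)** For small $U$, there are $\lessapprox n$ restrictions $h_v|_U$. This is $(*_{j-1})$.

**(B)** For a definable function $g\colon X\to A$, the pair $(g(v),h_v(g(v)))$ takes $\lessapprox n$ values. Indeed, substituting $g(x)$ for $y_j$ in $\varphi$ gives a formula with $s-1$ parameter variables, which has $\lesssim_n n$ types over $A$. The pair is determined by $g(v)$ and this type of $v$, so Lemma 6 applies.

A *state* is a triple $(X,U,E)$, where $X\subseteq V(G)$, $U\subseteq A$, and $E$ is a definable equivalence relation on $X$ with $\lessapprox n$ classes. We require that distinct equivalent vertices $v,v'$ satisfy $h_v|_U\ne h_{v'}|_U$.

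A class $Q$ *shatters* $D\subseteq U$ if, for some $v_0\in Q$, every subset of $D$ has the form $\{a\in D:h_v(a)\ne h_{v_0}(a)\}$ with $v\in Q$. The *dimension* of a state is the largest size of a set shattered by one of its classes. By monadic dependence, it is at most a constant $d_0$. In dimension $0$ all classes are singletons, so $|X|\lessapprox n$.

**Claim 1.** *For a state $(X,U,E)$ of positive dimension, either $|X|\lessapprox n$, or there is a state $(X^*,U^*,E^*)$ of smaller dimension with $|X|=O(\lambda|X^*|)$.*

*Proof.* For $U'\subseteq U$, let $M(U')$ count the pairs $([v]_E,h_v|_{U'})$ with $v\in X$. Thus $M(U)=|X|$. For small $U'$, bound (A) and Lemma 6 give $M(U')\lessapprox n$. So we may assume $M(U')<|X|/2$ for all small $U'\subseteq U$.

Delete elements from $U$ one at a time until the set becomes small, always choosing the deletion that decreases $M$ least. The total decrease exceeds $|X|/2$, and $\sum_{n/K<i\le n}1/i\le\lambda$. Hence at some set $U^*$ in this process, the least decrease is at least $|X|/(2\lambda|U^*|)$. Therefore
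$$L:=\sum_{a\in U^*}\big(M(U^*)-M(U^*-a)\big)\ge\frac{|X|}{2\lambda}.$$

Let $X'\subseteq X$ contain one vertex for each pair counted by $M(U^*)$. For $a\in U^*$, partition $X'$ according to $([v]_E,h_v|_{U^*-a})$, and call the parts of size at least two *$a$-groups*. Then $L$ is the sum of $|P|-1$ over all $a$ and all $a$-groups $P$. Let $J(v)$ be the set of those $a$ for which $v$ lies in an $a$-group, and let $X''=\{v\in X':J(v)\neq\emptyset\}$. We have $\sum_v|J(v)|\le2L$.

Apply Lemma 2 repeatedly within each $E$-class. This orders its vertices in $X''$ so that each is distinguished from all later ones by at most $C$ tuples of $\bigcup_{a\in U^*}Y_a$, where $C$ is a constant. Every member of an $a$-group except the last must use a tuple from $Y_a$. The sets $Y_a$ are disjoint, so $L\le C|X''|$.

Consequently $|X''|\ge|X|/(2C\lambda)$, and at least half of the vertices of $X''$ have $|J(v)|\le4C$. For such $v$, a uniformly random $R\subseteq U^*$ satisfies $|J(v)\cap R|=1$ with probability at least $2^{-4C}$. Fix $R$ for which
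$$X^*=\{v\in X'':|J(v)\cap R|=1\}$$
has size $\Omega(|X|/\lambda)$. For $v\in X^*$, let $g(v)$ be the element of $J(v)\cap R$. Marking $X'$, $U^*$ and $R$ makes $g$ definable.

Let $E^*$ be the refinement of $E$ on $X^*$ by the value of $(g(v),h_v(g(v)))$. By (B) and Lemma 6, $(X^*,U^*,E^*)$ is a state.

Suppose an $E^*$-class $Q$ shatters $D$. All $v\in Q$ have the same value $g(v)=a$ and the same $h_v(a)$, so $a\notin D$. Each $v\in Q$ has an $E$-equivalent vertex $v'\in X'$ such that $h_v$ and $h_{v'}$ differ, within $U^*$, exactly at $a$. So the $E$-class containing $Q$ shatters $D\cup\{a\}$. Hence the dimension has dropped. ⌟

Start from the state in which $X$ contains one vertex for each function $h_v$, $U=A$, and $E$ has one class. At most $d_0$ applications of Claim 1 give $|X|\lessapprox n$. This proves $(*_j)$. ∎

Proposition 7 provides small sets of witnesses.

**Lemma 8.** *For every colored formula $\rho(\bar x,\bar z)$ and every set $A$ of size $n\ge1$, there is $B\supseteq A$ with $|B|\lesssim_n n$ and the following property. Whenever $\bar a\in A^{|\bar z|}$ satisfies $\exists\bar x\,\rho(\bar x,\bar a)$, some $\bar b\in B^{|\bar x|}$ satisfies $\rho(\bar b,\bar a)$.*

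*If $\rho$ is uncolored and every uncolored formula $\psi$ with one object variable has $\pi_\psi(n)=O(n)$, then $|B|=O(n)$.*

*Proof.* Let $\ell=|\bar x|$ and $B_0=A$. Consider $\exists x_{i+1}\dots\exists x_\ell\,\rho$ with object variable $x_i$. Obtain $B_i$ from $B_{i-1}$ by adding one vertex for each type of this formula over $B_{i-1}$. A witness can then be chosen coordinate by coordinate, with $b_i\in B_i$. Take $B=B_\ell$. Its size is bounded by Proposition 7, or by the additional assumption. ∎

## 5 Boxes in definable equivalence relations

A *$k$-box of side $m$* is a set of $\ell$-tuples of the form $W_1\times\dots\times W_k$. Here the coordinates are partitioned into nonempty sets $I_1,\dots,I_k$, and each $W_i\subseteq V(G)^{I_i}$ has size $m$. Given an equivalence relation on a set $R$ of tuples, a box is *rainbow* if it lies in $R$ and its tuples are pairwise inequivalent.

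**Proposition 9.** *Fix $\ell,m\ge1$ and $k\ge0$. Let $E$ be a definable equivalence relation on a set $R\subseteq B_1\times\dots\times B_\ell$, where $|B_i|\le n$ for all $i$. If there is no rainbow $(k+1)$-box of side $m$, then $E$ has $\lesssim_n n^k$ classes.*

*Proof.* We use induction on $\ell$. If $k=0$, there are fewer than $m$ classes. If $k\ge\ell$, the bound is trivial. So assume $1\le k<\ell$. We may assume that $B_1$ is a largest of the sets and that $|B_1|=n$.

A class is *private* to $v\in B_1$ if all its tuples start with $v$. It suffices to find $v$ with $\lesssim_n n^{k-1}$ private classes. Deleting $v$ from $B_1$ destroys only those classes, and at most $\ell n$ such deletions, each from a currently largest set, empty $R$. The constants are uniform throughout, since the current sets can be marked by colors.

Let $E_v$ be the equivalence relation on $(\ell-1)$-tuples obtained from the classes private to $v$ by dropping the first coordinate. Let $\theta(v,\bar y)$ say that $\bar y$ lists the tuples of a rainbow $k$-box of side $m$ for $E_v$. Put $s=|\bar y|$, and let $\mathcal D_v$ be the family of the sets of entries of the tuples $\bar b$ satisfying $\theta(v,\bar b)$.

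For each $\bar b$, fewer than $m$ vertices $v$ satisfy $\theta(v,\bar b)$. Otherwise those vertices and the box listed by $\bar b$ would form a rainbow $(k+1)$-box. So each nonempty $\theta$-type is realized by fewer than $m$ vertices. By Proposition 7, there is $K$ with $1\le K\lesssim_n1$ such that every $U\subseteq B_2\cup\dots\cup B_\ell$ satisfies
$$|\{v\in B_1:\text{some member of }\mathcal D_v\text{ lies in }U\}|\le K|U|.$$

Choose $U$ at random, including each vertex with probability $p=1/(4\ell K)$. The left side has expectation at most $n/4$. Call $v$ *good* if it is counted with probability at most $1/2$. At least $n/2$ vertices are good.

If $v$ is good and $\mathcal D_v$ has $\nu$ disjoint members, then $1/2\le(1-p^s)^\nu$, so $\nu\le p^{-s}$. Hence $\mathcal D_v$ has an inclusion-minimal hitting set $Z_v$ of size at most $\tau:=sp^{-s}\lesssim_n1$.

**Claim 2.** *There is a random definable partial function $g$ on $B_1$ such that $\Pr[g(v)=z]\ge\gamma$ for all good $v$ and $z\in Z_v$, where $1/\gamma\lesssim_n1$.*

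*Proof.* Choose independent random sets $U$ and $U'$, with inclusion probabilities $q=1/(2\tau)$ and $1/2$. Let $g(v)$ be the unique element of $U'$ that lies in all members of $\mathcal D_v$ contained in $U$. Leave $g(v)$ undefined if there are no such members or no unique such element. Marking $U$ and $U'$ makes $g$ definable.

By minimality of $Z_v$, some $D\in\mathcal D_v$ has $D\cap Z_v=\{z\}$. Suppose that $D\subseteq U$, $U\cap Z_v=\{z\}$ and $U'\cap D=\{z\}$. Then every member of $\mathcal D_v$ inside $U$ contains $z$, and so $g(v)=z$. This event has probability at least $q^s(1-q)^\tau2^{-s}\ge q^s2^{-s-1}=:\gamma$. ⌟

We now count the classes private to good vertices $v$.

First consider those containing a tuple $v\bar u$ in which $\bar u$ avoids $Z_v$. The restriction of $E_v$ to tuples avoiding $Z_v$ is definable, after marking $v$ and $Z_v$, and it has no rainbow $k$-box. By induction, it has $\lesssim_n n^{k-1}$ classes. Summing over $v$ gives $\lesssim_n n^k$.

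Each remaining class contains a tuple $(v,u_2,\dots,u_\ell)$ with $u_i\in Z_v$ for some $i$. By Claim 2, there are a definable $g$ and an index $i\ge2$ such that at least a $\gamma/\ell$ fraction of these classes contain a tuple with $u_i=g(v)$. Restrict $E$ to the tuples satisfying $x_i=g(x_1)$, and drop coordinate $i$. A rainbow $(k+1)$-box of the resulting relation would lift to one of $E$, by putting $i$ in the same part as $1$. By induction, this relation has $\lesssim_n n^k$ classes.

Altogether, $\lesssim_n n^k$ classes are private to good vertices. Hence some good vertex has $\lesssim_n n^{k-1}$ private classes. ∎

## 6 Bounds on the number of types

We prove Theorem 2 for a first order formula $\varphi(\bar x,\bar y)$. Put $\ell=|\bar x|$. Let $k$ be the largest integer such that, for every $m$, some $G\in\mathcal C$ has a $k$-box of side $m$ whose tuples have pairwise different $\varphi$-types over $V(G)$. If no positive integer has this property, let $k=0$.

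### 6.1 The upper bound

Let $|A|=n$. We may assume $n\ge2$. Mark $A$, take $\chi$ from Lemma 1, and apply Lemma 8 to
$$\rho(\bar x,\bar z):=\forall\bar y\in A^{|\bar y|}\ \big(\varphi(\bar x,\bar y)\leftrightarrow\chi(\bar y,\bar z)\big).$$
We obtain a set $B$ with $|B|\lesssim_n n$ such that every $\varphi$-type over $A$ is realized in $B^\ell$.

Equality of $\varphi$-types over $V(G)$ is a definable equivalence relation on $B^\ell$, and it refines equality of types over $A$. By the choice of $k$, it has no rainbow $(k+1)$-box of side $m$, for a fixed $m$. Proposition 9 gives $|S^\varphi(G/A)|\lesssim_n n^k$. Corollary 5 reduces the power of $\nabla_\eta$ in this bound to $1$. This proves part 1.

### 6.2 The lower bound

Assume $k\ge1$, since otherwise there is nothing to prove. A box of side $m$ has $m^k$ types, and we must distinguish them using only $O(m)$ parameters.

We work in a sufficiently saturated model $\mathbb M$ of the sentences true throughout $\mathcal C$. Every sentence true in $\mathbb M$ holds in some member of $\mathcal C$. Hence all formulas have finite VC-dimension in $\mathbb M$. By Proposition 7 and Corollary 5, those with one object variable have $o(n^2)$ types over $n$-element sets.

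The next lemma, and the widening of indiscernible sequences that follows it, are known in the theory of monadic dependence [6, 9, 11]. We derive what we need from the bound just stated.

**Lemma 10.** *Let $(\bar a_i)_{i\in\mathbb R}$ be an indiscernible sequence in $\mathbb M$, let $b$ be an element, and let $\rho$ be a formula. There is $f\in\mathbb R$ such that the truth of $\rho(b,\bar a_{i_1},\dots,\bar a_{i_t})$ depends only on the order type of $(i_1,\dots,i_t,f)$.*

*Proof.* Let $P\subseteq\mathbb R^t$ be the set of index tuples for which the formula holds. Since all formulas have finite VC-dimension, $P$ is definable in $(\mathbb R,<)$ from finitely many parameters. This is the shrinking of indiscernibles of Baldwin and Benedikt [3]; see [29, Theorem 3.33]. In a dense linear order without endpoints, a definable set has a least finite set of parameters. Let $F$ be this set for $P$.

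For each $F'\subseteq\{1,\dots,n\}$ with $|F'|=|F|$, choose an automorphism $\sigma$ of $(\mathbb R,<)$ with $\sigma(F)=F'$. By indiscernibility and saturation, some element defines $\sigma(P)$ in the way that $b$ defines $P$. The sets $\sigma(P)$ are distinct, because their least parameter sets are distinct. All are definable over $\{1,\dots,n\}$, so they already differ on tuples from $\frac1{t+1}\mathbb Z\cap[0,n+1]$.

This gives $\binom n{|F|}$ types over $O(n)$ elements. Hence $|F|\le1$. ∎

One partition of the coordinates serves for boxes of arbitrarily large side. By Ramsey's theorem and compactness, we may therefore choose $\mathbb M$ containing an indiscernible sequence $(\bar a_i)_{i\in\mathbb R}$ with the following property. The term $\bar a_i$ contains subtuples $\bar w_i^1,\dots,\bar w_i^k$, and the tuples
$$\bar w(i_1,\dots,i_k)=\bar w^1_{i_1}\dots\bar w^k_{i_k}$$
have pairwise different $\varphi$-types over $\mathbb M$.

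Fix indices $j_1<\dots<j_{2k}$. A *separator* for them is a tuple listing, for each two distinct $\bar\imath,\bar\imath'\in\{j_1,\dots,j_{2k}\}^k$, a parameter tuple on which $\varphi$ distinguishes $\bar w(\bar\imath)$ from $\bar w(\bar\imath')$. A separator exists, and being one is a first order condition. We widen the sequence until all entries of some separator occur in its terms.

Suppose the first $e$ entries of a separator occur in the sequence, and let $b$ be the next entry. Quantify the remaining entries existentially. This gives a true statement $\rho(b,\bar a_{i_1},\dots,\bar a_{i_t})$, whose indices include $j_1,\dots,j_{2k}$ and the positions of the first $e$ entries. Let $f$ be given by Lemma 10.

By indiscernibility and saturation, for every $f'\in\mathbb R$ there is an element $b_{f'}$ that satisfies $\rho(b_{f'},\bar a_{i'_1},\dots,\bar a_{i'_t})$ whenever $(i_1',\dots,i_t',f')$ has the order type of $(i_1,\dots,i_t,f)$. Extract an indiscernible sequence from $(\bar a_ib_i)_{i\in\mathbb R}$, preserving all formulas that hold on all increasing tuples. The new sequence retains this property and the distinctness of the types. It contains the first $e+1$ entries of a separator.

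After finitely many steps, a whole separator occurs in the terms indexed by some set of $L$ reals that includes $j_1,\dots,j_{2k}$. Let $m\ge2k$. By indiscernibility, any $2k$ indices from $\{L,2L,\dots,mL\}$ have a separator within the terms $\bar a_1,\dots,\bar a_{(m+1)L}$.

Thus the $m^k$ tuples $\bar w(\bar\imath)$ with $\bar\imath\in\{L,\dots,mL\}^k$ have different types over a set of $O(m)$ elements. The existence of that many types over a set of that size is expressed by a sentence, so it holds in some $G\in\mathcal C$. Since $\pi_\varphi$ is monotone, $\pi_\varphi(n)=\Omega(n^k)$. This proves part 2. ∎

## 7 Types and locality

From now on $\mathcal C$ is a class of graphs. A *flip* of $G$ is obtained by choosing a partition of $V(G)$ and complementing adjacency between some pairs of parts, where a part may be paired with itself. The flip is *defined by a tuple* $\bar c$ if the entries of $\bar c$ are singleton parts and the other vertices are grouped by their neighbors in $\bar c$.

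We use the following consequence of Gaifman's theorem [21]; compare [28, Section 5]. For each quantifier rank there is $r$ such that, if two sets are at distance more than $r$ in the Gaifman graph of a structure, then the elements of one realize boundedly many types over the other. The bound depends on the formula and the signature, but $r$ does not depend on the signature.

Locality of order-invariant formulas goes back to Grohe and Schwentick [24]. We need the following variant.

**Lemma 11.** *For every order-invariant colored formula $\eta(x,y)$ there is $r$ such that for every $s$ there is $T$ with the following property. Suppose $X,Y\subseteq V(G)$ are at distance more than $r$ in a flip with at most $s$ parts, or are $r$-separated in $G$ by at most $s$ vertices. Then the vertices of $X$ realize at most $T$ $\eta$-types over $Y$.*

*Proof.* Take $r$ for the quantifier rank of $\eta$. For $0\le i\le r$, let $L_i$ be the set of vertices at distance $i$ from $X$ in the flip. Let $L_{r+1}$ contain all other vertices. Evaluate $\eta$ using an order in which $L_0<L_1<\dots<L_{r+1}$.

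Consider the structure consisting of the flipped graph, the colors, predicates for the parts and the layers, and the restriction of the order to pairs within one layer. The original edges and the full order are quantifier-free definable in it. Its Gaifman graph joins only equal or consecutive layers, so $X$ and $Y$ are at distance more than $r$. The fact above applies.

If instead $S$ is a separator of size at most $s$, then a flip with at most $s+2^s$ parts isolates the vertices of $S$. Apply the first case to $X-S$ and $Y$. ∎

**Lemma 12** (Flip-breakability). *If $\mathcal C$ is monadically dependent, then for every $r$ there are $s$ and a function $N$ with the following property. Any set of $N(m)$ vertices of $G\in\mathcal C$ contains two $m$-element subsets that are at distance more than $r$ in a flip defined by an $s$-tuple.*

This is the theorem of [15], which gives a flip with boundedly many parts, combined with the conversion to definable flips stated in [8, Section 1]. The conversion costs a factor of $5$ in the radius.

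A *diagonal* in an $\eta$-graph is a sequence of pairs $(w_i,v_i)$, where $w_i$ is the witness of an edge with end $v_i$, such that $\eta(w_i,v_j)$ holds exactly when $i=j$. Any $M$ edges contain a star or a matching with at least $\sqrt{M/2}$ edges. So their witnesses yield a diagonal of that length.

**Proposition 13.** *Let $\mathcal C$ be monadically dependent, and let $\eta(x,y)$ be an order-invariant colored formula. Then $\nabla_\eta(G,n)=O(\nabla_{\eta'}(G,n))$ for some colored first order formula $\eta'$. If every uncolored first order formula $\psi$ with one object variable has $\pi_\psi(n)=O(n)$, then $\nabla_\eta$ is bounded.*

*Proof.* Take $r$ from Lemma 11. Take $s$ and $N$ from Lemma 12 for radius $2r$, and then $T$ from Lemma 11 for $s+2^s$ parts. Let $H$ be an $\eta$-graph with vertex set $A$, and fix a witness for each edge.

The flips defined by an $s$-tuple $\bar z$ are described by finitely many quantifier-free formulas. So an uncolored first order formula can say that, in some flip defined by $\bar z$, two given $(T+1)$-tuples are at distance more than $2r$. Apply Lemma 8 to this formula, with $\bar z$ as the witness, to obtain $B\supseteq A$.

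For each description of a flip, consider the formula saying that $x$ and $y$ are at distance at most $r$ in that flip over $\bar z$. Combine these into one uncolored formula $\psi$ with object variable $x$, selecting among them by equalities between additional parameter variables.

We claim that fewer than $2N(T+1)^2$ witnesses have any given $\psi$-type over $B$. Otherwise there is a diagonal of length $N(T+1)$ in which all $w_i$ have the same type. By Lemma 12, two $(T+1)$-element sets $V_1,V_2$ of the vertices $v_i$ are at distance more than $2r$ in a flip defined by an $s$-tuple. By the choice of $B$, we may take this tuple from $B$.

In that flip, $w_1$ is at distance more than $r$ from one of the two sets, say $V_1$. Since all $w_i$ have the same $\psi$-type over $B$, they are all at distance more than $r$ from $V_1$. But they realize at least $T+1$ $\eta$-types over $V_1$, contradicting Lemma 11.

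Hence $|E(H)|=O(|S^\psi(G/B)|)$. The first assertion follows from Proposition 7, Lemma 8 and Corollary 5. The second follows from the last sentence of Lemma 8. ∎

*Proof of Theorem 2 for order-invariant formulas.* Expand each $G\in\mathcal C$ to a structure $G^\varphi$ by adding the relation defined by $\varphi$. Every colored first order formula $\eta$ on these structures translates into an order-invariant colored formula on $\mathcal C$. By Proposition 13 and Corollary 5,
$$\nabla_\eta(G^\varphi,n)=O(\nabla_{\eta'}(G,n))=o(n)$$
for a colored first order formula $\eta'$. So the $\eta$-graphs of the expanded class omit some clique, and that class is monadically dependent. Apply Section 6 to it and to the new atomic formula. The displayed inequality converts the error term into one on $G$. ∎

## 8 Classes without an error term

*Proof of Theorem 3.*

**(3 ⇒ 2 ⇒ 1).** Under condition 3, the $\eta$-graphs omit large cliques, so $\mathcal C$ is monadically dependent. Theorem 2 then gives condition 2, which implies condition 1.

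**(1 ⇒ 3).** Suppose $\mathcal C$ is not monadically dependent. Then the theory of some ultraproduct of its members is not monadically dependent. By Braunfeld and Laskowski [9] (see also [11, Definition 2.12]), a model of this theory has a *tuple-coding configuration*. This consists of a formula $\theta$, tuples $\bar a_i,\bar b_j$ and single elements $c_{ij}$, for $i,j\in\mathbb Q$, with
$$\theta(\bar a_i,\bar b_j,c_{i'j'})\iff(i,j)=(i',j').$$
It gives $n^2$ types of one variable over $O(n)$ elements. For each $n$ this transfers to a member of $\mathcal C$, contradicting condition 1. Hence $\mathcal C$ is monadically dependent, and Proposition 13 gives condition 3.

**(4 ⇒ 3).** Given an $\eta$-graph $H$, discard the at most $|V(H)|$ edges whose chosen witnesses lie in $V(H)$. A fixed transduction produces the $1$-subdivision of the remaining graph. These subdivisions contain no $K_{2,2}$, so they form a class of bounded expansion. This bounds the density of $H$.

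**(3 ⇒ 4).** Let $\mathcal D$ be a $K_{t,t}$-free class transduced from $\mathcal C$. Suppose that a member of $\mathcal D$ contains an induced subdivision of $H$ in which every edge is subdivided at most $r$ times. By Dvořák's characterization of bounded expansion [19], it suffices to bound the density of $H$ for each fixed $r$.

The subdivided edges form an $\eta$-graph of a member of $\mathcal C$. To see this, mark the subdivision vertices, and let $\eta(x,y)$ say that the transduced graph has a path of length at most $r$ from $x$ to $y$ whose internal vertices are marked. So there are $O(|V(H)|)$ subdivided edges.

The other edges form a definable binary relation on $V(H)$ that contains no $2$-box of side $t$. Apply Proposition 9 to equality on this relation, with $\ell=2$ and $k=1$. Together with condition 3, it bounds their number by $O(|V(H)|)$ as well. ∎

## 9 Bounds for nowhere dense classes

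We need two known results. The first is uniform quasi-wideness for tuples [28, Section 4]. For a nowhere dense class and any radius, there are $s$ and a polynomial $N$ such that any $N(m)$ pairs of vertices include $m$ pairs that are mutually separated, at that radius, by one set of at most $s$ vertices.

The second concerns weak coloring numbers. For an ordered graph, let $\mathrm{WReach}_r[v]$ be the set of vertices $u$ that are the least vertex on some path of length at most $r$ from $v$ to $u$. Zhu [31] showed that, in a suitable order, the sizes of these sets are bounded by a polynomial in the maximum density of depth-$r$ minors. The polynomial depends only on $r$.

*Proof of Theorem 4.* Let $H$ be an $\eta$-graph of $G$ with vertex set $A$, where $|A|\le n$, and with density $d\ge1$. We show that $d=O(\nabla_{r'}(G,n))$ for some fixed $r'$. Take $r$ from Lemma 11, take $s$ and $N$ for radius $2r$ as above, and take $T$ from Lemma 11 for $s$.

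Fix a witness for each edge. For every witness $w$ and each end $v$ of its edge, keep a bounded family of $w$–$v$ paths of length at most $r$, as follows. Starting from $S_0=\emptyset$, keep one such path avoiding $S_0$, if there is one. If $|S_0|<s$, recurse on $S_0\cup\{u\}$ for every vertex $u$ of that path. Then, for any $S$ with $|S|\le s$, if some such path avoids $S$, a kept path does too.

Let $G'$ be the subgraph consisting of $A$, the witnesses and the kept paths. It has $O(dn)$ vertices. Order it so that all sets $\mathrm{WReach}_{2r}[\cdot]$ have size at most $D$, where $D$ is polynomial in $\nabla_{2r}(G,O(dn))$.

Put $B=\bigcup_{a\in A}\mathrm{WReach}_r[a]$. Any path of length at most $r$ in $G'$ from a witness $w$ to $A$ has its least vertex in $\mathrm{WReach}_r[w]\cap B$. If this set is nonempty and $b$ is its largest element, then it is contained in $\mathrm{WReach}_{2r}[b]$. So each witness is $r$-separated from $A$ in $G'$ by one of $|B|+1\le2D|A|$ sets of size at most $D$. Some such set $Z$ serves at least $d/(2D)$ witnesses, which yield a diagonal of length at least $\sqrt{d/(4D)}$.

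Suppose this length is at least $N(D+T+1)$. Then $D+T+1$ of its pairs are mutually $2r$-separated in $G$ by a set $S$ with $|S|\le s$. For each of these pairs in which $S$ does not $r$-separate $w_i$ from $v_i$, some kept path between them avoids $S$. These paths are pairwise disjoint and all meet $Z$, so there are at most $D$ of them.

For the remaining pairs, of which there are at least $T+1$, the set of the $w_i$ is $r$-separated by $S$ from the set of the $v_i$. This contradicts Lemma 11.

Hence $d\le4D\,N(D+T+1)^2\le c\,\nabla_{2r}(G,cdn)^c$ for a constant $c$. Corollary 5 and Lemma 3 give an $r'$ with
$$d^2=O\big(\nabla_{r'}(G,cdn)\big)=O\big(d\cdot\nabla_{r'}(G,n)\big).$$
This proves the first assertion.

For the second, let $H$ be a depth-$r$ minor of $G$ with at most $n$ vertices and sufficiently large density. Lemma 4 gives a graph $H'$ with at most $n$ vertices and at least the same density, whose $1$-subdivision is a depth-$(3r+1)$ minor of $G$.

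Pass to the following subgraph of $G$. For each vertex of $H'$, keep a rooted spanning tree of its branch set, of depth at most $3r+1$. For each edge of $H'$, keep a path of length $O(r)$ that joins its two trees through the branch set of its subdivision vertex, and mark one internal vertex of this path.

This subgraph belongs to $\mathcal C$. In it, $H'$ is an $\eta$-graph on the roots, where $\eta(x,y)$ says that $x$ and $y$ are joined by a path of length $O(r)$ with no marked internal vertex. ∎
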